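\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{corstar}[thmstar]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
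\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Circ}{\operatorname{Circ}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\LARGE\bf Group von Neumann algebras with\\[0.5ex] prescribed fundamental group}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every countable subgroup of $\R_+^*$ is the fundamental group of the II$_1$ factor $L(G)$ of a countable icc group $G$. We also realize uncountable subgroups of every Hausdorff dimension in $(0,1)$. To our knowledge, $\{1\}$ and $\R_+^*$ were the only groups previously known to occur for group factors. Both results follow from a complete classification of a family of group factors, together with all their amplifications.
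\end{abstract}

\section*{Introduction}

In \cite{MvN43}, Murray and von Neumann associated a II$_1$ factor $L(G)$ with every countable group $G$ that has infinite conjugacy classes (\emph{icc}). In the same article they defined the \emph{fundamental group} of a II$_1$ factor $M$,
$$\cF(M):=\{t>0\mid M^t\cong M\},$$
where $M^t$ is the amplification of $M$ by $t$. They showed that the hyperfinite II$_1$ factor $R$ has fundamental group $\R_+^*$. Which other subgroups of $\R_+^*$ arise has been a basic question ever since.

For general II$_1$ factors with separable predual, much is known. Popa realized every countable subgroup in \cite{Po06b}, and other constructions were given in \cite{IPP08,Ho09}. Popa and Vaes realized a large class of uncountable subgroups in \cite{PV10a}; see also \cite{De10}. These examples are crossed products, or free products of amplifications, and they do not come with a presentation as a group factor.

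For group factors, the known computations give one of two answers. On the one hand, $\cF(L(G))=\R_+^*$ when $L(G)$ is McDuff and when $G=\F_\infty$ (\cite{Vo90,Ra92}). By the recent preprint \cite{OA26}, which we do not use, this extends to all nonabelian free groups. On the other hand, $\cF(L(G))=\{1\}$ for $G=\Z^2\rtimes\mathrm{SL}_2(\Z)$ (\cite{Po06a}), for the W$^*$-superrigid groups of \cite{IPV13} and for the property (T) groups of \cite{CDHK24,CIOS23}. Connes proved in \cite{Co80} that $\cF(L(G))$ is countable whenever $G$ has property (T), but his argument produces no nontrivial element. As far as we know, it has remained open whether a group factor can have a fundamental group other than $\{1\}$ and $\R_+^*$.

We answer this by classifying a family of group factors. Let $\cR$ be the ergodic hyperfinite equivalence relation of type II$_\infty$, on a standard measure space $(Y,\nu_0)$ with $\nu_0$ invariant. We call a measure on $Y$ \emph{admissible} if it is $\sigma$-finite and equivalent to $\nu_0$. It need not be invariant.

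\begin{thmstar}\label{thm.A}
To every admissible measure $\nu$ one can associate a countable icc group $G_\nu$, in such a way that the following statements are equivalent for all admissible $\nu,\nu'$ and all $t>0$.
\begin{itemize}
\item $L(G_\nu)\cong L(G_{\nu'})^t$.
\item There is an automorphism $\theta$ of $\cR$ with $\nu'(\theta(U))=t\,\nu(U)$ for all Borel sets $U\subset Y$.
\end{itemize}
\end{thmstar}

Following \cite{AN87,PV10a}, a nonzero $\sigma$-finite Borel measure $\eta$ on $\R$ is called \emph{ergodic} if every translate of $\eta$ is either equal to $\eta$ or singular to $\eta$, and if $\eta$ is invariant and ergodic under some countable subgroup of $\R$. Denote by $H_\eta$ the group of all translations that preserve $\eta$. The counting measure on a countable subgroup $Q<\R$ is ergodic, with $H_\eta=Q$. There are also ergodic measures for which $H_\eta$ is uncountable and has any prescribed Hausdorff dimension in $(0,1)$; see \cite{Aa87,PV10a}.

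\begin{corstar}\label{cor.B}
For every ergodic measure $\eta$ on $\R$, there is a countable icc group $G$ with $\cF(L(G))=\exp(H_\eta)$. In particular, every countable subgroup of $\R_+^*$ is the fundamental group of a group factor, and so are uncountable subgroups of every Hausdorff dimension in $(0,1)$. Moreover, $G$ can be chosen such that all amplifications of $L(G)$ are group factors.
\end{corstar}
\begin{proof}
By Theorem \ref{thm.A}, we have $L(G_\nu)^t\cong L(G_{\nu/t})$, and $\cF(L(G_\nu))$ is the set of constants by which automorphisms of $\cR$ scale $\nu$. So we only have to find a suitable measure $\nu=f\nu_0$. By ergodicity, every automorphism $\theta$ of $\cR$ scales $\nu_0$ by a constant $a>0$. It then scales $\nu$ by $t$ if and only if $f\circ\theta=(t/a)f$ a.e.

If $H_\eta=\{0\}$, let $f$ be $1$ on a set of $\nu_0$-measure one and $2$ elsewhere. The equality $f\circ\theta=(t/a)f$ forces $t=a$. Then $\theta$ preserves $\{f=1\}$, so that $t=a=1$.

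If $H_\eta\neq\{0\}$, choose a nontrivial countable subgroup $Q<H_\eta$ under which $\eta$ is ergodic. Note that $\eta$ is infinite. Let $\Z\curvearrowright(X,\mu)$ be a Bernoulli shift. By \cite{Dy59,CFW81}, we may take for $\cR$ the orbit relation of $Q\times\Z\curvearrowright(\R\times X,\eta\times\mu)$. Put $f(r,x)=e^r$. For $h\in H_\eta$, the automorphism $(r,x)\mapsto(r+h,x)$ scales $\nu$ by $e^h$. Conversely, let $\theta$ scale $\nu$ by $t$ and $\nu_0$ by $a$. Then $\theta$ translates the first coordinate by $h:=\log(t/a)$. So $\eta(U+h)=a\,\eta(U)$ for all Borel sets $U\subset\R$. As $\eta$ is an ergodic measure, we get $a=1$, $h\in H_\eta$ and $t=e^h$.
\end{proof}

\begin{remark}
Taking $H_\eta=\{0\}$, we obtain icc groups $(G_t)_{t>0}$ whose factors are pairwise nonisomorphic and satisfy $L(G_t)\cong L(G_1)^t$. This is opposite to the behavior of the groups in \cite{IPV13}, for which no nontrivial amplification of $L(G)$ is a group factor.
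\end{remark}

We now sketch the proof of Theorem \ref{thm.A}. The group $G_\nu$ is the fundamental group of a tree of groups with abelian edge groups. Its nonamenable vertex groups have the form $\Lambda_n\times\Gamma$, where $\Lambda_n$ is abelian and $\Gamma$ is a fixed property (T) group with $\cF(L(\Gamma))=\{1\}$. The difficulty is to store an arbitrary real function $d\nu/d\nu_0$ in a discrete group. We do so with linear actions on the compact duals of the $\Lambda_n$. Over every point of a base space, such an action has one ergodic component of prescribed measure, and all its other components are null. The idea of encoding real numbers as measures of subsets in the dual of a module over $\Z/2\Z$ comes from work on the Atiyah problem (\cite{Au13,Gr14}).

The rigidity half of the theorem follows the strategy that Meesschaert used in \cite{Me15} for crossed products by Baumslag--Solitar groups. One intertwines the vertex subalgebras of two isomorphic factors in both directions. Control of relative commutants upgrades this to a unitary conjugacy. The invariants are then read off from the decomposition of $L^2(M)$ as a bimodule over the vertex subalgebra. That method goes back in turn to \cite{IPP08}, and our way of extracting an equivalence relation from an abelian subalgebra is close to \cite{MV14}. Here we apply it to infinitely many vertex subalgebras at once (Theorem \ref{thm.conj}). The finite index part of the bimodule recovers the ergodic components above, and its remaining part recovers $\cR$.

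For the converse, we show that $L(G_\nu)\ovt\B(\ell^2)$ is generated by an operator-valued circular system that depends only on these same invariants (Theorem \ref{thm.model}). This step is inspired by the compression formulas of \cite{Vo90,DR00} and uses the formalism of \cite{Sh99}. The use of ergodic measures to produce uncountable fundamental groups is due to Popa and Vaes (\cite{PV10a}).

\section{Preliminaries}

All von Neumann algebras have separable predual. We write $\E_B$ for the trace preserving conditional expectation onto $B$, and $e_{ij}$ for matrix units. We put $\N=\{1,2,\dots\}$, $\ell^2=\ell^2(\N)$, $B^d=M_d(\C)\ot B$ and $B^\infty=B\ovt\B(\ell^2)$. For II$_1$ factors, $M\cong M'^{\,t}$ if and only if there is an isomorphism $\alpha:M^\infty\to M'^\infty$ with $\Tr\circ\alpha=t\Tr$.

\subsection{Intertwining and trees of groups}

\begin{theorem}[{\cite[Theorem 2.1 and Corollary 2.3]{Po06b}}]\label{thm.popa}
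Let $(M,\tau)$ be tracial, and let $Q\subset pMp$ and $B\subset M$ be von Neumann subalgebras. The following are equivalent, and we write $Q\prec B$ when they hold.
\begin{enumerate}
\item $pL^2(M)$ has a nonzero $Q$-$B$-subbimodule that is finitely generated over $B$.
\item There are a normal, possibly nonunital, $*$-homomorphism $\psi:Q\to B^d$ and a nonzero partial isometry $x\in M_{1,d}(\C)\ot pM$ with $ax=x\psi(a)$ for all $a\in Q$.
\item No sequence of unitaries $u_n\in Q$ satisfies $\|\E_B(yu_nz)\|_2\to0$ for all $y,z\in M$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.3]{IPP08}, see also \cite[Section 5]{PV10b}}]\label{thm.ipp}
Let $M=M_1*_BM_2$ be a tracial amalgamated free product with $B$ amenable. If $P\subset pMp$ is a II$_1$ factor with property (T), then $P\prec M_1$ or $P\prec M_2$.
\end{theorem}

We need the following consequence for infinite trees of groups.

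\begin{lemma}\label{lem.tree}
Let $G$ be the fundamental group of a countable tree of countable groups with amenable edge groups. Let $P$ be a II$_1$ factor with property (T), and let $\cH$ be a nonzero $P$-$L(G)$-bimodule that is finitely generated over $L(G)$. Then there is a nonamenable vertex group $\Sigma$ such that $\cH$ contains a nonzero $P$-$L(\Sigma)$-subbimodule that is finitely generated over $L(\Sigma)$.
\end{lemma}
\begin{proof}
Call a subgroup $\Sigma<G$ \emph{good} if $\cH$ contains such a subbimodule. This subbimodule is then given by a nonzero normal $*$-homomorphism $\psi:P\to L(\Sigma)^d$. So $\Sigma$ is nonamenable. By Theorem \ref{thm.popa}, every subgroup $\Sigma_0<\Sigma$ with $\psi(P)\prec L(\Sigma_0)^d$ is good as well.

The group $G$ is good, say through $\psi$. It is the increasing union of the fundamental groups $\Sigma_m$ of a sequence of finite subtrees. By property (T), the expectations onto $L(\Sigma_m)^d$ converge to the identity in $\|\cdot\|_2$, uniformly on the unit ball of $\psi(P)$ (see \cite[Section 4]{Po06a}). By condition 3 of Theorem \ref{thm.popa}, some $\Sigma_m$ is good. Removing a leaf writes $\Sigma_m$ as an amalgamated free product over an edge group. One of the two factors is good by Theorem \ref{thm.ipp}. We conclude by induction on the number of vertices.
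\end{proof}

\subsection{Operator-valued circular systems}\label{sec.circ}

Let $B$ be a von Neumann algebra with a normal faithful semifinite trace $\Tr$, and let $\cK$ be a $B$-bimodule. Consider the Fock space
$$L^2(B)\oplus\bigoplus_{n\geq1}(\cK\oplus\overline{\cK})^{\ot_Bn}$$
with its creation operators $\ell(\cdot)$. For a left and right bounded vector $\xi\in\cK$, put $c(\xi):=\ell(\xi)+\ell(\overline\xi)^*$. We denote by $\Circ(B,\cK)$ the von Neumann algebra generated by $B$ and all $c(\xi)$. Compression to $L^2(B)$ is a normal faithful conditional expectation $\E_B$, and $\Tr\circ\E_B$ is a trace. The algebra is already generated by $B$ and the $c(\xi)$ with $\xi$ in any set of bounded vectors generating $\cK$. The $B$-valued $*$-moments of the $c(\xi)$ are sums over noncrossing pairings, and are determined by the left and right $B$-valued inner products.

We refer to \cite{Sh99} and \cite[Section 3]{KV19} for these facts and for the following standard properties. The semifinite case reduces to the finite one, since $\Circ(B,\cK)$ is generated by the increasing union of the algebras $\Circ(pBp,p\cK p)$ when the finite trace projections $p\in B$ increase to $1$. All identifications in (C1)--(C3) preserve the traces.

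\begin{itemize}
\item[(C1)] $\Circ(B,\bigoplus_i\cK_i)$ is the free product of the $\Circ(B,\cK_i)$ with amalgamation over $B$.
\item[(C2)] If $B\subset B_1$ with a trace preserving conditional expectation, then
$$B_1*_B\Circ(B,\cK)=\Circ\bigl(B_1,L^2(B_1)\ot_B\cK\ot_BL^2(B_1)\bigr).$$
\item[(C3)] $\Circ(B,\cK)^\infty=\Circ(B^\infty,\ell^2\ot\cK\ot\overline{\ell^2})$.
\item[(C4)] Let $\beta:B\to B'$ be an isomorphism with $\Tr\circ\beta=t\Tr$, and let $U:\cK\to\cK'$ be a unitary with $U(a\xi b)=\beta(a)U(\xi)\beta(b)$. Then $\beta$ extends to an isomorphism $\Circ(B,\cK)\to\Circ(B',\cK')$ that scales the trace by $t$.
\end{itemize}
In (C4), the extension sends $c(\xi)$ to $c(t^{1/2}U\xi)$. Indeed, $t^{1/2}U$ intertwines both operator-valued inner products.

\subsection{Measure spaces over a Bernoulli shift}\label{sec.meas}

Let $(Z,\lambda)$ be a standard $\sigma$-finite measure space. An $L^\infty(Z)$-bimodule is given by a projection valued measure on $Z\times Z$. We call the class of this measure the \emph{measure class of the bimodule}. Let $\fm$ be a measure class on $Z\times Z$ whose first marginal is the class of $\lambda$. Disintegration over the first coordinate gives measure classes $\fm_z$ on $Z$, defined for a.e.\ $z$. If a nonsingular isomorphism $\theta$ satisfies $(\theta\times\theta)(\fm)=\fm'$, then $\theta(\fm_z)=\fm'_{\theta(z)}$ for a.e.\ $z$. We say that $\theta:(Z,\lambda)\to(Z',\lambda')$ has \emph{ratio} $t$ if $\lambda'(\theta(U))=t\lambda(U)$ for all Borel sets $U$.

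Throughout the paper, $\kk$ is the field with two elements, $X:=\kk^\Z$ carries the Haar measure $\mu$, and $T$ is the shift on $X$. We write $\Lambda:=\widehat X$ and $A:=L(\Lambda)=L^\infty(X)$. By \cite{Dy59,CFW81}, we may assume that $Y=X\times\N$, that $\nu_0$ is the product of $\mu$ and the counting measure, and that $(x,i)$ and $(x',i')$ are $\cR$-equivalent if and only if $x'\in T^\Z x$.

A \emph{space over $X$} is a space $(Z,\lambda)$ with a Borel map $\pi:Z\to X$ such that $\pi_*\lambda$ has the same null sets as $\mu$. Write $\lambda=\int\lambda_x\,d\mu(x)$. We denote by $\fm(Z)$ the measure class on $Z\times Z$ of
$$\sum_{j\in\Z}\int_X\lambda_x\times\lambda_{T^jx}\;d\mu(x).$$
So $\fm(Z)_z$ is the class of $\sum_j\lambda_{T^j\pi(z)}$. If a.e.\ $\lambda_x$ is infinite and nonatomic, then $Z$ is isomorphic over $X$ with $(X\times\R_+,\mu\times\Leb)$, by Rokhlin's classification of measurable partitions (\cite{Ro49}).

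\section{Construction of the groups $G_\nu$}\label{sec.constr}

The following proposition allows us to write a real function into an algebraic action. Compact groups always carry their Haar probability measure.

\begin{proposition}\label{prop.gadget}
Let $w:X\to[0,1/2]$ be upper semicontinuous. There are an infinite compact metrizable $\kk$-vector space $\Omega$ and a countably infinite locally finite group $E$, acting essentially freely on $X\times\Omega$ by continuous linear automorphisms that fix the first coordinate, with the following property. For every $x\in X$, the action on $\{x\}\times\Omega$ has an invariant subset $S_x$ of measure $w(x)$, on which it is ergodic if $w(x)>0$, and the algebra of invariant functions on the complement of $S_x$ is diffuse.
\end{proposition}
\begin{proof}
\textbf{Claim. There are a set $J\subset\N$, integers $n_j\geq1$ and cylinder sets $U_j\subset X$ such that $2w=\prod_{j\in J}(1-2^{-n_j}1_{U_j})$.}

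The function $g:=-\log(2w):X\to[0,\infty]$ is lower semicontinuous. So it is the limit of an increasing sequence of locally constant functions $g_m:X\to[0,\infty)$. The numbers $a_n:=-\log(1-2^{-n})$ are positive and tend to $0$. Hence every nonnegative locally constant function can be uniformly approximated from below by finite sums of functions $a_n1_U$, with $U$ a cylinder set. Starting from $h_0=0$, we can therefore add such a finite sum to $h_{m-1}$ to obtain $h_m$ with $g_m-2^{-m}\leq h_m\leq g_m$. Then $h_m$ increases to $g$, which proves the claim.

Write $U_j=\{x\mid x_i=c_{j,i}\text{ for all }i\in I_j\}$ with $I_j\subset\Z$ finite. Put $J_0:=J\cup\{0\}$, $n_0:=0$ and
$$\Omega_0:=\kk\times\prod_{j\in J_0}(\kk^{n_j}\times\kk^\N).$$
We write the points of $\Omega_0$ as $(\eps,(z_j,y_j)_j)$. Define linear maps on $X\times\Omega_0$ by
$$\ell_0:=\eps\qquad\text{and}\qquad\ell_j:=(x_i-\eps c_{j,i})_{i\in I_j}\quad(j\in J).$$
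Let $E^{(j)}$ be the group of transformations of $X\times\Omega_0$ that only change the coordinates $(z_j,y_j)$, and do so by
$$(z_j,y_j)\mapsto\bigl(\alpha z_j+\beta\ell_j,\;y_j+\gamma(\ell_j,z_j)\bigr).$$
Here $\alpha\in\mathrm{GL}(n_j,\kk)$, the maps $\beta$ and $\gamma$ are linear, and $\gamma$ takes values in the finitely supported sequences $\kk^{(\N)}$. These groups are locally finite and commute with each other, and $E^{(0)}$ is infinite. Put $E:=\bigoplus_{j\in J_0}E^{(j)}$.

Fix $x$ and $\eps$. The set of $(z_j,y_j)$ with $(\ell_j,z_j)\neq0$ is $E^{(j)}$-invariant. Two of its points lie in the same orbit exactly when their $y_j$-coordinates differ by an element of $\kk^{(\N)}$. So $E^{(j)}$ is ergodic on this set whenever it is nonempty. Consequently, for fixed $x$, the group $E$ is ergodic on
$$S_x:=\{(\ell_j,z_j)\neq0\text{ for all }j\in J_0\}$$
if this set is not null. The condition for $j=0$ says that $\eps=1$. In that case, $\ell_j=0$ if and only if $x\in U_j$. By the claim, $S_x$ has measure $w(x)$. The complement of $S_x$ is covered by the invariant sets $\{(\ell_j,z_j)=0\}$. On such a set, $y_j$ is an invariant function with nonatomic distribution.

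Finally, put $\Omega:=\Omega_0\times\kk^E$ and let $E$ act on $\kk^E$ by the Bernoulli shift. This shift is essentially free and weakly mixing. So the diagonal action is essentially free and has no new invariant functions.
\end{proof}

Fix once and for all an icc property (T) group $\Gamma$ such that $P:=L(\Gamma)$ has trivial fundamental group. Such groups exist by \cite{CDHK24,CIOS23}. We write $\Gamma^{*k}$ for the free product of $k$ copies of $\Gamma$.

Let $\nu=f\nu_0$ be admissible. By Lusin's theorem, we can partition $Y$, up to a null set, into compact sets $C_n\times\{i_n\}$, $n\in\N$, on each of which $f$ is continuous. Choose integers $k_n\geq1$ with $k_n\geq2f$ on $C_n\times\{i_n\}$. Put $w_n(x):=f(x,i_n)/k_n$ for $x\in C_n$ and $w_n(x):=0$ otherwise. Applying Proposition \ref{prop.gadget} to $w_n$ gives an action of a group $E_n$ on $X_n:=X\times\Omega_n$. Let $\mu_n$ be the Haar measure of $X_n$ and put $\Lambda_n:=\widehat{X_n}$. The projection $X_n\to X$ embeds $\Lambda$ into $\Lambda_n$, and $E_n$ fixes $\Lambda$ pointwise.

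\begin{definition}
Let $F:=\langle b\rangle*\F_\infty$ act on $\Lambda$, with $b$ acting by the shift and $\F_\infty$ acting trivially. Let $E_n*\Gamma^{*k_n}$ act on $\Lambda_n$, with $\Gamma^{*k_n}$ acting trivially. We define
$$K_0:=\Lambda\rtimes F,\qquad K_n:=\Lambda_n\rtimes(E_n*\Gamma^{*k_n}),\qquad G_\nu:=K_0*_\Lambda K_1*_\Lambda K_2*_\Lambda\cdots.$$
\end{definition}

The group depends on the choices we made, and all statements below hold for every choice. The subgroup $\Lambda$ is normal in $G_\nu$, and its nontrivial elements have infinite orbits under $b$. The quotient $G_\nu/\Lambda$ is a free product of infinitely many nontrivial groups. Hence $G_\nu$ is icc.

Let $Z_n$ be the space of ergodic components of $E_n\curvearrowright X_n$, with the image $\overline\mu_n$ of $\mu_n$. We define the following space over $X$:
$$(Z,\lambda):=\bigsqcup_{n\in\N}(Z_n,k_n\overline\mu_n).$$

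\begin{lemma}\label{lem.Z}
As a space over $X$, the space $(Z,\lambda)$ is isomorphic with the disjoint union of $(Y,\nu)$ and $(Y\times\R_+,\nu_0\times\Leb)$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop.gadget}, the fiber of $(Z_n,k_n\overline\mu_n)$ over $x$ has exactly one atom if $x\in C_n$, and its mass is $k_nw_n(x)=f(x,i_n)$. It has no atom if $x\notin C_n$. Together these atoms form a copy of $(Y,\nu)$. The nonatomic part of each fiber has mass at least $1/2$, for every $n$. So the rest of $Z$ has infinite nonatomic fibers. The same holds for $Y\times\R_+$, so both are isomorphic with $X\times\R_+$.
\end{proof}

Let $A_0\subset R$ be a Cartan subalgebra of the hyperfinite II$_1$ factor. Define the tracial von Neumann algebras
$$D_k:=R*_{A_0}\bigl(A_0\ovt L(\Gamma^{*k})\bigr)\qquad\text{and}\qquad D:=D_1.$$

\begin{lemma}\label{lem.D}
There are trace preserving isomorphisms $L(K_n)\cong L^\infty(Z_n)\ovt D_{k_n}$ and $M_k(\C)\ot D_k\cong D$, for the normalized traces. The first one is the identity on $L^\infty(Z_n)$.
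\end{lemma}
\begin{proof}
We have that
$$L(K_n)=\bigl(L^\infty(X_n)\rtimes E_n\bigr)*_{L^\infty(X_n)}\bigl(L^\infty(X_n)\ovt L(\Gamma^{*k_n})\bigr).$$
The group $E_n$ is infinite and locally finite, and it acts essentially freely. Dye's theorem (\cite{Dy59}), applied to the ergodic components, identifies $L^\infty(X_n)\subset L^\infty(X_n)\rtimes E_n$ with $L^\infty(Z_n)\ovt A_0\subset L^\infty(Z_n)\ovt R$. This gives the first isomorphism.

For the second one, take a free ergodic probability measure preserving action $E\curvearrowright X'$ of an infinite locally finite group. Let $E':=E\times\Z/k\Z$ act on $X'\times\Z/k\Z$ by the product action. Again by Dye's theorem,
$$D\cong L^\infty(X'\times\Z/k\Z)\rtimes(E'*\Gamma),$$
where $\Gamma$ acts trivially. This action is induced from the action on $X'$ of the kernel $\Sigma$ of the homomorphism $E'*\Gamma\to\Z/k\Z$. By the Kurosh subgroup theorem, $\Sigma$ is the free product of $E$ and $k$ conjugates of $\Gamma$. These conjugates act trivially. So $D\cong M_k(\C)\ot(L^\infty(X')\rtimes\Sigma)\cong M_k(\C)\ot D_k$.
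\end{proof}

\section{Unitary conjugacy of the vertex subalgebras}\label{sec.conj}

Write $G:=G_\nu$ and $V:=\{(n,i)\mid n\in\N,\ 1\leq i\leq k_n\}$. For $v=(n,i)$, let $\Gamma_v$ be the $i$-th copy of $\Gamma$ in $K_n$, and put $\Lambda_v:=\Lambda_n$ and $G_v:=\Lambda_v\times\Gamma_v$. Then $G$ is the fundamental group of the following tree of groups.
\begin{itemize}
\item The root $\Lambda\rtimes\langle b\rangle$ is joined to infinitely many copies of $\Lambda\times\Z$, and to each $\Lambda_n\rtimes E_n$, by edges with group $\Lambda$.
\item The vertex $\Lambda_n\rtimes E_n$ is joined to each $G_{(n,i)}$ by an edge with group $\Lambda_n$.
\end{itemize}
All edge groups are abelian, and the $G_v$ are the only nonamenable vertex groups. We collect their von Neumann algebras in a single subalgebra:
$$\cM:=L(G)\ovt\B(\ell^2(V))\ovt\B(\ell^2),\qquad\cN:=\bigoplus_{v\in V}L(G_v)\ot e_{vv}\ovt\B(\ell^2)\subset\cM.$$
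Objects associated with a second admissible measure $\nu'$ carry a prime. The next theorem is the counterpart of the conjugacy theorem in \cite[Section 3]{Me15}.

\begin{theorem}\label{thm.conj}
For every isomorphism $\alpha:\cM\to\cM'$, the subalgebras $\alpha(\cN)$ and $\cN'$ are unitarily conjugate in $\cM'$.
\end{theorem}
\begin{proof}
Put $e_{v,ij}:=1\ot e_{vv}\ot e_{ij}$ and $e_v:=e_{v,11}$. Inside $e_v\cN e_v=L(G_v)e_v$, we have the commuting subalgebras $P_v:=L(\Gamma_v)e_v$ and $A_v:=L(\Lambda_v)e_v$. The projection $\alpha(e_v)$ has finite trace.

\textbf{Claim 1. For every $v\in V$, there is a partial isometry $x_v\in\cM'$ such that $x_vx_v^*=\alpha(e_v)$ and $x_v^*\alpha(e_v\cN e_v)x_v\subset\cN'$.}

Let $r\leq\alpha(e_v)$ be a nonzero projection commuting with $\alpha(P_v)$. For any $v'\in V'$, the space $rL^2(\cM')e_{v'}$ is a nonzero $P_v$-$L(G')$-bimodule, finitely generated over the factor $L(G')$. By Lemma \ref{lem.tree} and Theorem \ref{thm.popa}, there are a normal $*$-homomorphism $\psi:P_v\to\cN'$ with $\Tr(\psi(e_v))<\infty$ and a nonzero partial isometry $x\in r\cM'$ such that
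$$\alpha(a)x=x\psi(a)\quad\text{for all }a\in P_v.$$
The projection $xx^*\leq r$ commutes with $\alpha(P_v)$. The projection $x^*x\leq\psi(e_v)$ commutes with $\psi(P_v)$, so it lies in $\cN'$ by Lemma \ref{lem.control} below. Hence $x^*\alpha(P_v)x=x^*x\psi(P_v)\subset\cN'$.

By a maximality argument, we find countably many such partial isometries whose left supports are orthogonal and sum to $\alpha(e_v)$. Multiply them on the right by adjoints of isometries in $1\ot1\ot\B(\ell^2)\subset\cN'$ with orthogonal ranges, and let $x_v$ be the sum. Then $x_vx_v^*=\alpha(e_v)$ and $x_v^*\alpha(P_v)x_v\subset\cN'$. The algebra $x_v^*\alpha(A_v)x_v$ commutes with the nonamenable factor $x_v^*\alpha(P_v)x_v$ and has the same unit. So it lies in $\cN'$, again by Lemma \ref{lem.control}. This proves Claim 1.

Choose isometries $s_{v,i}\in\cN'$, for $v\in V$ and $i\in\N$, with orthogonal ranges. Put
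$$W:=\sum_{v,i}\alpha(e_{v,i1})\,x_v\,s_{v,i}^*.$$
Then $WW^*=1$, and the injective $*$-homomorphism $\beta:=W^*\alpha(\cdot)W$ maps $\cN$ into $\cN'$. In particular, $q:=W^*W$ belongs to $\cN'$. The same construction for $\alpha^{-1}$ gives $W'\in\cM$ with $W'W'^*=1$ such that $\beta':=W'^*\alpha^{-1}(\cdot)W'$ maps $\cN'$ into $\cN$.

\textbf{Claim 2. We have $\beta(\cN)=q\cN'q$, and $q$ is equivalent to $1$ in $\cN'$.}

Put $U:=\alpha^{-1}(W)W'$. Then $UU^*=1$ and $\beta'\circ\beta=U^*(\cdot)U$, so that $U^*\cN U\subset\cN$. Let $e\in\cN$ be a nonzero projection of finite trace. The algebra $e\cN e$ has no amenable direct summand, and
$$a(eU)=(eU)(U^*aU)\quad\text{for all }a\in e\cN e.$$
Lemma \ref{lem.control} gives $eU\in\cN$. Letting $e$ increase to $1$, we get $U\in\cN$. Since $\beta'(q)=U^*U$, it follows that
$$\beta'(q\cN'q)\subset U^*U\cN U^*U=U^*\cN U=\beta'(\beta(\cN)).$$
As $\beta'$ is injective, $q\cN'q=\beta(\cN)$. By symmetry, $\beta\circ\beta'=U'^*(\cdot)U'$ for some $U'\in\cN'$ with $U'U'^*=1$. Because $U'^*U'=\beta(\beta'(1))\leq q$, the projections $q$ and $1$ are equivalent in $\cN'$. This proves Claim 2.

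Take $s\in\cN'$ with $ss^*=q$ and $s^*s=1$. Then $u:=Ws$ is a unitary and $u^*\alpha(\cN)u=s^*q\cN'qs=\cN'$.
\end{proof}

The proof relied on the following control of relative commutants and intertwiners.

\begin{lemma}\label{lem.control}
Let $p\in\cN$ be a projection of finite trace and $Q\subset p\cN p$ a von Neumann subalgebra without amenable direct summand. Let $\psi:Q\to\cN$ be a normal, possibly nonunital, $*$-homomorphism. If $x\in p\cM$ satisfies $ax=x\psi(a)$ for all $a\in Q$, then $x\in\cN$. In particular, $Q'\cap p\cM p\subset\cN$.
\end{lemma}
\begin{proof}
The $\cN$-bimodule $L^2(\cM)\ominus L^2(\cN)$ is a direct sum of amplifications of the $L(G_v)$-$L(G_{\tilde v})$-bimodules $\ell^2(G_vgG_{\tilde v})$, where $v\neq\tilde v$ or $g\notin G_v$. The group $\Sigma:=G_v\cap gG_{\tilde v}g^{-1}$ fixes two different vertices of the Bass--Serre tree, so it is abelian. Since $\ell^2(G_vgG_{\tilde v})$ is a Connes tensor product of $\ell^2(G_v)$ and $\ell^2(G_{\tilde v})$ over $L(\Sigma)$, it is weakly contained in the coarse bimodule. Hence so is $L^2(\cM)\ominus L^2(\cN)$.

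The element $y:=x-\E_\cN(x)$ is a vector in this bimodule, and $ay=y\psi(a)$ for all $a\in Q$. So $\varphi(a):=\Tr(y^*ay)$ is a normal finite trace on $Q$, with $\varphi(ac)=\langle ay\psi(c),y\rangle$ for all $a,c\in Q$. By the weak containment, the functional $a\ot c^{\rm op}\mapsto\varphi(ac)$ is continuous for the minimal tensor norm. By \cite{Co76}, the direct summand of $Q$ that supports $\varphi$ is amenable. Thus $\varphi=0$ and $y=0$.
\end{proof}

\section{A circular model for $L(G_\nu)$}\label{sec.model}

Equip $B_Z:=L^\infty(Z)\ovt D^\infty$ with the trace $\lambda\ot\Tr$, where $\Tr$ is the product of the normalized trace of $D$ and the usual trace of $\B(\ell^2)$. Consider the $B_Z$-bimodule
$$\cK_Z:=L^2(Z\times Z,\fm(Z))\ot L^2(D^\infty)\ot L^2(D^\infty)\ot\ell^2.$$
The left action uses the first copies of $Z$ and $D^\infty$, and the right action uses the second copies. Up to isomorphism, $\cK_Z$ does not depend on the choice of a measure in the class $\fm(Z)$.

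\begin{theorem}\label{thm.model}
There is a trace preserving isomorphism $L(G_\nu)^\infty\cong\Circ(B_Z,\cK_Z)$.
\end{theorem}
\begin{proof}
Inside $L(G_\nu)\ovt\B(\ell^2)$, consider the subalgebras
$$\cA:=\bigoplus_{n\in\N}A\ot e_{nn},\qquad\cP:=\bigoplus_{n\in\N}L(K_n)\ot e_{nn},\qquad\cQ:=L(K_0)\ovt\B(\ell^2).$$

\textbf{Claim 1. $L(G_\nu)\ovt\B(\ell^2)=\cP*_\cA\cQ$.}

The two algebras generate, because $\cQ$ contains the matrix units. The space $\cP\ominus\cA$ is densely spanned by the $d\ot e_{nn}$ with $d\in L(K_n)\ominus A$. The space $\cQ\ominus\cA$ is densely spanned by the $y\ot e_{mn}$ where either $y\in L(K_0)\ominus A$, or $y\in A$ and $m\neq n$. Take a nonzero alternating product of such elements, of length at least two. Whenever two letters $d$ are separated by a letter $y\in A$, they belong to different algebras $L(K_n)$. So the first tensor leg of the product is a reduced word in $L(K_0)*_AL(K_1)*_A\cdots$. Its expectation onto $A$ is zero, which proves Claim 1.

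Identify $\cA=L^\infty(X\times\N)$. For $m,n\in\N$ and $j\in\Z$, let $\cK_{m,n,j}$ be the $\cA$-bimodule $L^2(X)$, on which $\cA$ acts on the left through $x\mapsto(T^jx,m)$ and on the right through $x\mapsto(x,n)$. Put $\cK_0:=\bigoplus_{m,n,j}\cK_{m,n,j}\ot\ell^2$.

\textbf{Claim 2. $\cQ\cong\Circ(\cA,\cK_0)$, by an isomorphism that is the identity on $\cA$ and preserves $\E_\cA$.}

Let $\Delta$ be the following oriented graph on $\N$, with edges labeled by integers. For each triple $(m,n,j)$, take countably infinitely many edges $e$ from $n$ to $m$ with label $j$. For each such $e$, add a loop $\hat e$ at $n$ with label $0$. Choose a spanning tree consisting of edges with label $0$. The other edges form a free basis of $\pi_1(\Delta)$, and the labels define a homomorphism $\pi_1(\Delta)\to\Z$. One basis element $b$ has label $1$. After multiplying the other basis elements by powers of $b$, they all have label $0$. So we may identify $\pi_1(\Delta)$ with $F$ in such a way that an element with label $j$ acts on $X$ by $T^j$.

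For any edge $e$ from $n$ to $m$, let $g_e\in F$ be the corresponding element, which is trivial for the edges of the tree. Put $u_e:=u_{g_e}\ot e_{mn}$. These partial isometries and $\cA$ generate $\cQ$. A nonempty reduced path in $\Delta$ is either not closed or represents a nontrivial element of $F$. In both cases, the corresponding product of the $u_e$ and $u_e^*$ has expectation zero onto $\cA$. So the algebras $\cQ_e:=(\cA\cup\{u_e,u_{\hat e}\})''$, one for each pair $(e,\hat e)$, are free over $\cA$.

Fix such a pair, with $e$ of type $(m,n,j)$. In the corner given by $1\ot e_{nn}$, choose a quarter-circular element $h$ that generates the same von Neumann algebra as the Haar unitary $u_{\hat e}$. Put $c:=u_eh$. By polar decomposition, $\cA$ and $c$ generate $\cQ_e$. We compare $c$ with $c(\xi)$, where $\xi\in\cK_{m,n,j}$ is the constant function $1$. Both elements intertwine $A\ot e_{nn}$ and $A\ot e_{mm}$ along $T^j$. So it suffices to compare the expectations of words in the element and its adjoint.

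If $m=n$, then $u_e$ is a Haar unitary that is free from $h$. Hence $c$ is circular in $L(F)\ot e_{nn}$ by \cite{Vo90}, and the expectations are the scalar circular moments. If $m\neq n$, then $c^2=0$, and the moments of $c^*c$ and $cc^*$ in their respective corners are the Catalan numbers. In both cases, these are also the moments of $c(\xi)$. So $\cQ_e\cong\Circ(\cA,\cK_{m,n,j})$, and Claim 2 follows from (C1).

The two claims and (C2) give
$$L(G_\nu)\ovt\B(\ell^2)\cong\Circ(\cP,\cK_1),\qquad\cK_1:=L^2(\cP)\ot_\cA\cK_0\ot_\cA L^2(\cP).$$
By Lemma \ref{lem.D}, we have $L(K_n)=L^\infty(Z_n)\ovt D_{k_n}$, with $A\subset L^\infty(Z_n)$. So the summand of $\cK_1$ that comes from $\cK_{m,n,j}$ is
$$L^2\Bigl(Z_m\times Z_n,\int_X(\overline\mu_m)_{T^jx}\times(\overline\mu_n)_x\,d\mu(x)\Bigr)\ot L^2(D_{k_m})\ot L^2(D_{k_n}),$$
and it occurs with infinite multiplicity.

Now amplify once more by $\B(\ell^2)$ and use (C3). The isomorphism $M_k(\C)\ot D_k\cong D$ gives an isomorphism $D_k^\infty\cong D^\infty$ under which the trace of $D_k^\infty$ becomes $k\Tr$. Since $\lambda=k_n\overline\mu_n$ on $Z_n$, we obtain a trace preserving isomorphism $\cP^\infty\cong B_Z$ that is the identity on $L^\infty(Z)$. Summing over $m$, $n$ and $j$, and using the infinite multiplicities, it identifies $\ell^2\ot\cK_1\ot\overline{\ell^2}$ with $\cK_Z$.
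\end{proof}

\section{Proof of the main theorem}

Let $\nu,\nu'$ be admissible measures and let $t>0$. We first translate the second statement of Theorem \ref{thm.A} into a statement about $Z$ and $Z'$.

\begin{lemma}\label{lem.translate}
The following are equivalent.
\begin{enumerate}
\item There is an automorphism of $\cR$ that has ratio $t$ as a map $(Y,\nu)\to(Y,\nu')$.
\item There is an isomorphism $\theta:(Z,\lambda)\to(Z',\lambda')$ of ratio $t$ with $(\theta\times\theta)(\fm(Z))=\fm(Z')$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem.Z}, we may identify both $Z$ and $Z'$ with $Y\sqcup(Y\times\R_+)$. For $z$ lying over $y\in Y$, let $[y]$ be the $\cR$-class of $y$. Then $\fm(Z)_z$ is the class of the counting measure on $[y]$ plus the Lebesgue measures on the half-lines $\{y'\}\times\R_+$, $y'\in[y]$. The same holds for $Z'$.

$2\Rightarrow1$. A point $z$ is an atom of $\fm(Z)_z$ exactly when $z\in Y$. In that case, the atoms of $\fm(Z)_z$ are the points of $[z]$. So $\theta$ restricts to an automorphism of $\cR$, and this restriction has ratio $t$.

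$1\Rightarrow2$. The given automorphism $\theta$ scales $\nu_0$ by a constant $a>0$. Extend it to $Y\times\R_+$ by $\theta(y,s):=(\theta(y),ts/a)$. The extension has ratio $t$. By the description above, it carries $\fm(Z)$ to $\fm(Z')$.
\end{proof}

Next we decompose $L^2(\cM)$ over the center of $\cN$. Let $(X_V,\mu_V)$ be the disjoint union, over $v=(n,i)\in V$, of copies of $(X_n,\mu_n)$. It is a space over $X$, and
$$(\cN,\Tr)=\bigl(L^\infty(X_V)\ovt P^\infty,\mu_V\ot\Tr\bigr).$$
Let $\cS$ be the equivalence relation on $X_V$ in which two points are equivalent when they lie in copies of the same $X_n$ and belong to the same $E_n$-orbit. The space of ergodic components of $\cS$ is $Z$. Since $X_n$ occurs $k_n$ times, the quotient map $X_V\to Z$ sends $\mu_V$ to $\lambda$. It commutes with the maps to $X$, so it also sends $\fm(X_V)$ to $\fm(Z)$.

\begin{lemma}\label{lem.bimod}
Let $\fm$ be the measure class of the $L^\infty(X_V)$-bimodule $L^2(\cM)$. For a.e.\ $\xi\in X_V$, the atomic part of $\fm_\xi$ is the class of the counting measure on the $\cS$-class of $\xi$, and its nonatomic part is $\fm(X_V)_\xi$.
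\end{lemma}
\begin{proof}
Fix a copy of $X_n$ and a copy of $X_m$ in $X_V$. The corresponding part of $L^2(\cM)$ is a multiple of the $L(\Lambda_n)$-$L(\Lambda_m)$-bimodule $\ell^2(G_\nu)$. The spectral measure of the vector $\delta_g$ is the Haar measure of the annihilator in $X_n\times X_m$ of the subgroup
$$\{(c,c')\in\Lambda_n\times\Lambda_m\mid c=gc'g^{-1}\}.$$
If $n=m$ and $g\in K_n$, this annihilator is the graph of an element of $E_n$, and every element of $E_n$ occurs in this way.

In all other cases, Bass--Serre theory for the amalgamated free product over the normal subgroup $\Lambda$ gives $K_n\cap gK_mg^{-1}=\Lambda$. So $\Lambda_n\cap g\Lambda_mg^{-1}=\Lambda$. If $g$ acts on $X$ by $T^j$, the spectral measure of $\delta_g$ is therefore
$$\int_X(\mu_n)_{T^jx}\times(\mu_m)_x\,d\mu(x).$$
Every $j\in\Z$ occurs for all $n$ and $m$, as one sees by taking $g=b^jg_0$ with $g_0\in\F_\infty\setminus\{e\}$.

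The vectors $\delta_g$ are total. So $\fm$ is the sum of the counting measure class of $\cS$ and the class $\fm(X_V)$. Each $(\mu_n)_x$ is the Haar measure of the infinite compact group $\Omega_n$. Hence the classes $\fm(X_V)_\xi$ are nonatomic, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
We show that $L(G_\nu)\cong L(G_{\nu'})^t$ is equivalent to statement 2 of Lemma \ref{lem.translate}.

Assume first that this statement holds. Then $\theta$ and the identity of $D^\infty$ define an isomorphism $B_Z\to B_{Z'}$ that scales the trace by $t$. Since $\theta\times\theta$ carries $\fm(Z)$ to $\fm(Z')$, it induces a unitary $\cK_Z\to\cK_{Z'}$ that is bimodular for this isomorphism. By (C4) and Theorem \ref{thm.model}, there is an isomorphism $L(G_\nu)^\infty\to L(G_{\nu'})^\infty$ that scales the trace by $t$. So $L(G_\nu)\cong L(G_{\nu'})^t$.

Conversely, let $\alpha:\cM\to\cM'$ be an isomorphism with $\Tr\circ\alpha=t\Tr$. By Theorem \ref{thm.conj}, we may assume that $\alpha(\cN)=\cN'$. The restriction
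$$\alpha:L^\infty(X_V)\ovt P^\infty\to L^\infty(X_{V'})\ovt P^\infty$$
disintegrates into a nonsingular isomorphism $\Theta:X_V\to X_{V'}$ and a measurable field of automorphisms of $P^\infty$. These automorphisms preserve the trace, because $\cF(P)=\{1\}$. So for a projection $p\in P^\infty$ of trace $1$ and a Borel set $U\subset X_V$, we have
$$\mu_{V'}(\Theta(U))=\Tr(\alpha(1_U\ot p))=t\,\mu_V(U).$$
Thus $\Theta$ has ratio $t$.

The map $t^{-1/2}\alpha$ extends to a unitary $L^2(\cM)\to L^2(\cM')$ that is bimodular for $\alpha$. So $\Theta\times\Theta$ carries the measure class of the $L^\infty(X_V)$-bimodule $L^2(\cM)$ to that of the $L^\infty(X_{V'})$-bimodule $L^2(\cM')$. It respects the decomposition of the conditional classes into their atomic and nonatomic parts. By Lemma \ref{lem.bimod}, $\Theta$ is an isomorphism of $\cS$ onto $\cS'$, and $\Theta\times\Theta$ carries $\fm(X_V)$ to $\fm(X_{V'})$. Passing to the spaces of ergodic components, $\Theta$ induces an isomorphism $\theta:(Z,\lambda)\to(Z',\lambda')$ of ratio $t$ that carries $\fm(Z)$ to $\fm(Z')$. This is statement 2 of Lemma \ref{lem.translate}.
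\end{proof}

\section{Two comments on the groups $G_\nu$}

Our first comment concerns central sequences.

\begin{proposition}
Every $L(G_\nu)$ has property Gamma. If $\cF(L(G_\nu))\neq\R_+^*$, then $L(G_\nu)$ is not McDuff.
\end{proposition}
\begin{proof}
By Rokhlin's lemma, there are sets $U_m\subset X$ with $\mu(U_m)=1/2$ and $\mu(U_m\triangle TU_m)\to0$. The projections $1_{U_m}\in A$ commute with $\F_\infty$ and with all $K_n$, $n\geq1$, and they asymptotically commute with $u_b$. So they form a nontrivial central sequence. The second statement holds because McDuff factors have fundamental group $\R_+^*$.
\end{proof}

Our second comment concerns what is not proved here. The groups $G_\nu$ are not finitely generated, so they do not have property (T). We do not know whether the factor of a finitely generated group can have a fundamental group other than $\{1\}$ and $\R_+^*$. In particular, our results do not address Connes's problem of determining $\cF(L(G))$ for property (T) groups $G$ (see \cite{CK26}). Nor do we know whether the fundamental group of every II$_1$ factor with separable predual is also that of a group factor.

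\end{document}
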